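# Quasi-isometric diversity of Tarski monsters and of free Burnside groups

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $G$ be a group with a finite generating set, and let $\mathcal S_k$ be the set of its relations of length at most $k$. For $m\ge k$, the *Dehn spectrum* $f_G(k,m,n)$ is the largest area over $\mathcal S_m$ of a word of length at most $n$ in $\langle\!\langle\mathcal S_k\rangle\!\rangle$. One writes $f\preccurlyeq g$ if, for some integer $C$,
$$f(k,Cm,n)\le Cg(Ck,m,Cn)+Cn/m+C\qquad\text{whenever } m\ge Ck.\tag{1}$$

**Previous results.** Osin and Rybak [12] introduced this quasi-isometry invariant. For $r\ge4$, $p\ge2$ and large odd $N$, they found $2^{\aleph_0}$ groups on $r$ generators, of exponent $Np$, with pairwise incomparable Dehn spectra. Their groups are central extensions of the free Burnside group $B(r,N)$, with composite exponent and infinite centre. They also asked when two free Burnside groups are quasi-isometric [12, Problem 6.5].

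Olshanskii [10] constructed $2^{\aleph_0}$ *isomorphism* classes of Tarski monsters of large prime exponent. Continuum many *quasi-isometry* classes are known for simple torsion groups with no bound on the exponent, and for torsion-free Tarski monsters [9]. Ersoy's recent work [6] also obtains quasi-isometric diversity only in the torsion-free case. To my knowledge, [12] remains the best result in bounded exponent, and no two infinite free Burnside groups were known to be non-quasi-isometric.

**Theorem A.** *Let $\Gamma$ be a non-cyclic torsion-free hyperbolic group. For every sufficiently large odd $N$, there are $2^{\aleph_0}$ quotients of $\Gamma$ such that:*

1. *each is infinite, simple, 2-generated and of exponent exactly $N$, and all its proper subgroups are cyclic;*
2. *their Dehn spectra are pairwise incomparable;*
3. *none of them embeds quasi-isometrically into another.*

For prime $N$ these groups are Tarski monsters. They have property (T) if $\Gamma$ does.

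Taking direct products with $\mathbb Z/M$ gives 2-generated groups satisfying (2) and (3) in every exponent $M$ whose odd part is large. This includes all exponents treated in [12]. Exponents with small odd part, such as powers of $2$, are not covered.

**Theorem B.** *For every $N$ there is $M_0$ with the following property. If $M\ge M_0$ is odd and $s\ge2$, then no finitely generated group of exponential growth and exponent at most $N$ embeds quasi-isometrically into $B(s,M)$.*

The group $B(s,M)$ has exponential growth [1]. Hence it is not quasi-isometric to $B(r,N)$, for any $r$ and either parity of $N$. In particular, **the groups $B(2,M)$ fall into infinitely many quasi-isometry classes**. This partly answers the problem above. It does not separate nearby exponents or different ranks.

**Sources of the methods.** Proposition 3.2 adapts the induction of Delzant–Gromov [5] and Coulon [2]. The words in Proposition 3.3 follow Olshanskii [11], with uniform constants. The Baire category framework comes from [9, 12]. Proposition 5.1 uses a maximal-stretch argument familiar from non-embedding results for diamond graphs. Lemma 5.2 is modelled on [12, §5.2].

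## 2. Admissible actions

Fix $\delta\ge1$ larger than the absolute constant $\delta_1$ of Theorem 3.1. In §§2–4, constants implied by $O(\cdot)$ depend only on $\delta$.

Let $G$ act isometrically on a length space $X$ that is $\delta$-hyperbolic in the four-point sense, with base point $o$. Put $|g|=d(o,go)$, and let $\ell(g)$ be the stable translation length. The action is *proper* if all sets $\{g:|g|\le t\}$ are finite. A *segment* $[x,y]$ is a path of length at most $d(x,y)+1$. Let $U(x,y;\varepsilon)$ be the set of elements moving both $x$ and $y$ by at most $\varepsilon$.

For a proper cobounded action, every element $g$ of infinite order is loxodromic. Its *cylinder* $Y_g$ is the usual path-connected $O(1)$-thickening of its axis [2]. The stabilizer of $Y_g$ is the maximal virtually cyclic subgroup $E(g)$ containing $g$. Write $Y^{+e}$ for the $e$-neighbourhood of $Y$, and put $\operatorname{ov}(Y,Y')=\operatorname{diam}(Y^{+5\delta}\cap Y'^{+5\delta})$.

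The following standard facts hold for some $\sigma\ge1$ depending only on $\delta$.

* **(H1)** Let $g,h\in U(x,y;\varepsilon)$. They move every point of $[x,y]$ by at most $\varepsilon+\sigma$. If $z\in[x,y]$ is at distance at least $10(\varepsilon+\sigma)$ from both ends, then $[g,h]$ and its conjugates by $g$ and $h$ move $z$ by at most $\sigma$. So does $g$, if it has finite order.
* **(H2)** Every finite subgroup moves some point by at most $\sigma$.
* **(H3)** A loxodromic $g$ moves points of $Y_g$ by at most $\ell(g)+\sigma$. Moreover, $d(x,Y_g)\le d(x,gx)+\sigma\log_2(2+1/\ell(g))$.
* **(H4)** $\ell(g)\ge|g|-2(g^{-1}o,go)_o-\sigma$.
* **(H5)** For cylinders, $\operatorname{diam}(Y^{+e}\cap Y'^{+e})\le\operatorname{ov}(Y,Y')+2e+\sigma$.

For (H1), note that $g$ and $h$ act on the middle of $[x,y]$ as translations, up to $O(1)$. For the second part of (H3), some $m=O(1+1/\ell(g))$ makes $[x,g^mx]$ pass $O(1)$-close to $Y_g$. This segment stays within $d(x,gx)+O(\log 2m)$ of $\langle g\rangle x$.

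Say that the action satisfies $\mathrm{Ac}(D)$ if $U(x,y;\sigma)$ generates a trivial or infinite cyclic group whenever $d(x,y)\ge D$.

**Lemma 2.1.** *Suppose the action is proper and cobounded, satisfies $\mathrm{Ac}(D)$, and $G$ has no involutions.*

*(a) $E(g)$ is infinite cyclic for every loxodromic $g$.*

*(b) If $d(x,y)\ge D+25(\varepsilon+\sigma)$, then $U(x,y;\varepsilon)$ generates a trivial or infinite cyclic group.*

*Proof.* (a) The group $E(g)$ is finite-by-$\mathbb Z$. A torsion element of it commutes with a power of $g$. By (H1), it moves arbitrarily distant points by at most $\sigma$, so it is trivial.

(b) Apply (H1) at two points of $[x,y]$ at distance at least $D$. Non-trivial elements of $U=U(x,y;\varepsilon)$ then have infinite order. Suppose $c=[g,h]\ne1$ with $g,h\in U$. Then $c$, $gcg^{-1}$ and $hch^{-1}$ lie in one infinite cyclic group. Thus $g,h\in E(c)$, which is abelian, a contradiction. So $U\subseteq E(g)$ for any non-trivial $g\in U$. ∎

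**Constants.** Choose the following in order:

* $\rho\ge\rho_0$ (from Theorem 3.1), large in terms of $\delta$, with $\rho\ge1000\sinh5\sigma$;
* $A=100\rho$, and a sufficiently large multiple $L$ of $A$;
* any $\tau>0$ that is small enough in terms of these, and $\lambda=\sqrt\tau$;
* any odd $N\ge\tau^{-2}$.

Call $(G,X,o)$ *admissible* if:

* **(A1)** the action is proper and $Go$ is $2\rho$-dense;
* **(A2)** $\mathrm{Ac}(A)$ holds;
* **(A3)** every $g$ satisfies $g^N=1$ or $\ell(g)\ge\tau$.

Call it *weakly admissible* if the same holds with $\mathrm{Ac}(2A)$ in (A2).

**Lemma 2.2.** *Let $(G,X,o)$ be admissible, and let $F_1,\dots,F_n$ be finite groups of exponent dividing $N$. Then $G^*=G*F_1*\dots*F_n$ has a weakly admissible action on a space containing $X$ isometrically and $G$-equivariantly, with $|f|\le20\sigma$ for $f\in F_i$.*

*Proof.* Take copies of $X$ indexed by $G^*/G$, and a point for each coset $gF_i$. For all $g\in G^*$ and all $i$, join $go$ to $gF_i$ by an edge of length $10\sigma$. This tree of spaces is $\delta$-hyperbolic, and normal forms give (A1) and (A3).

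A non-trivial element moves the midpoint of each new edge by at least $10\sigma$. Suppose $d(x,y)\ge2A$ and $U=U(x,y;\sigma)\neq\{1\}$. By (H1), $[x,y]$ contains no such midpoint. So it lies within $5\sigma$ of one copy of $X$, and $U$ preserves that copy. Apply $\mathrm{Ac}(A)$ to the projections of $x$ and $y$ to it. ∎

## 3. Adding relators

We use the geometric small cancellation theorem [2, 5], in the form given in [3, §4] and [4, Theorem A.3].

**Theorem 3.1.** *There are $\delta_0,\delta_1,\Delta_0,\rho_0>0$ with the following property. Let $G$ act on a $\delta'$-hyperbolic length space $Z$, where $\delta'\le\delta_0$, and let $\rho\ge\rho_0$. Let $\mathcal Q$ be a $G$-invariant family of pairs $(H,Y)$, where $H\lhd\operatorname{Stab}(Y)$ is generated by a loxodromic element with cylinder $Y$.*

*Assume that the $5\delta'$-neighbourhoods of the cylinders of distinct pairs meet in diameter at most $\Delta_0$. Assume that non-trivial elements of each $H$ have translation length at least $10\pi\sinh\rho$.*

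*Form $\dot Z$ by attaching a hyperbolic cone of radius $\rho$ over each $Y$. Let $K$ be generated by the groups $H$. Then:*

* **(S1)** *$\dot Z/K$ is a $\delta_1$-hyperbolic length space.*
* **(S2)** *The stabilizer in $G/K$ of the image of the apex over $Y$ is naturally $\operatorname{Stab}(Y)/H$.*
* **(S3)** *If $x$ is at distance at least $\rho/10$ from all apices, then $B(x,\rho/20)$ projects isometrically onto $B(\bar x,\rho/20)$. Every non-trivial element of $K$ moves such an $x$ by at least $\rho/5$.*

We also use basic properties of the cone-off metric $\dot d$ [2]. The open cones are the disjoint open $\rho$-balls about the apices, and distinct apices are at least $2\rho$ apart. On $Z$ we have $\dot d\le d_Z$, and
$$\dot d(x,y)<2\rho\quad\Longrightarrow\quad d_Z(x,y)\le\pi\sinh\big(\dot d(x,y)/2\big).\tag{2}$$

Call a finite, possibly empty, family $r_1,\dots,r_T$ *tight* if $\ell(r_i)\ge1/\tau$ for all $i$, and
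$$\operatorname{ov}(Y_{r_i},gY_{r_j})\le100L\quad\text{unless } i=j \text{ and } g\in\langle r_i\rangle.$$

**Proposition 3.2.** *Let $(G,X,o)$ be weakly admissible and let $r_1,\dots,r_T$ be tight. Let $K$ be the normal closure of the $r_i$ and of all $g^N$ with $\ell(g)\le1$. Then $\bar G=G/K$ has an admissible action with the following properties.*

*(a) $|\bar g|\le\lambda|g|$. No non-trivial element of $K$ has $|g|\le1/\lambda$. Finite subgroups of $G$ embed in $\bar G$.*

*(b) Every finite subgroup of $\bar G$ is cyclic or isomorphic to a subgroup of $G$. If $0<\ell(g)\le1$ and $E(g)=\langle g\rangle$, then $\bar g$ has order $N$.*

*(c) If $T=0$, every $\bar g$ has a preimage with $|g|\le C_0(|\bar g|+2)$, where $C_0$ depends only on $\tau$ and $N$.*

*Proof.* Let $\mathcal Q$ consist of the translates of the pairs $(\langle r_i\rangle,Y_{r_i})$, and of the pairs $(\langle r^N\rangle,Y_r)$ with $E(r)=\langle r\rangle$ and $0<\ell(r)\le1$.

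Two distinct cylinders of the second kind have overlap $O(A)$, by (H3) and Lemma 2.1. For mixed pairs, (H3) and (H5) give
$$\operatorname{ov}(Y_r,Y_{r_i})\le\operatorname{ov}(rY_{r_i},Y_{r_i})+O(1)\le100L+O(1).$$
Multiply the metric by $\lambda$. The overlaps become $O(\lambda L)$, while the relators have translation length at least $\tau^{-1/2}$. So Theorem 3.1 applies to $Z=\lambda X$.

Put $\bar X=\dot Z/K$. Property (a) follows from (S3). For its last clause, (H2) and (A1) conjugate any finite subgroup into $\{|g|\le5\rho\}$, and $5\rho\le1/\lambda$.

*Step 1: (A1) and (c).* The orbit of $\bar o$ is $(\rho+2\lambda\rho)$-dense. Each $H$ has $D_0$-dense orbits in its cylinder, where $D_0=\max\{N,\ell(r_1),\dots,\ell(r_T)\}+O(1)$.

Cut $[\bar o,\bar g\bar o]$ into at most $|\bar g|+2$ pieces of length at most $1$. Push the cut points radially to the image of $X$. Two consecutive resulting points either lie in the base of one cone or are at distance at most $3$. By (2), they have preimages in $X$ at distance at most $C_0=\max\{D_0,\pi\sinh(2)/\lambda\}$. Hence $\bar g$ has a preimage with $|g|\le C_0(|\bar g|+2)$. This proves properness and (c).

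*Step 2: lifting, and (b).* Call a point *thick* if it is at distance at least $\rho/2$ from all apices. An element moving a non-thick point by at most $3\sigma$ fixes the nearby apex.

By (S3), a path of thick points lifts to $\dot Z$. If $\bar g$ moves every point of the path by at most $3\sigma$, it has a unique preimage moving the lifted points by the same amounts. Indeed, such a preimage exists uniquely at each point and is locally constant. By uniqueness, if $\bar g$, $\bar h$ and $\bar g\bar h$ all lift in this way, the lift of the product is the product of the lifts.

Apply this at a point given by (H2). Every finite subgroup of $\bar G$ then fixes an apex or lifts isomorphically to $G$. Together with (S2), this proves (b) and shows that torsion elements have order dividing $N$.

*Step 3: if $\bar g\ne1$ fixes an apex $\bar v$ and moves $\bar z$ by at most $2\sigma$, then $d(\bar v,\bar z)<3\rho/2$.*

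Suppose not. Take a subpath of $[\bar v,\bar z]$ whose distance from $\bar v$ goes from $\rho/2$ to $3\rho/2$ and stays in that range. It is thick, and $\bar g$ moves its points by at most $3\sigma$. Lift the path and $\bar g$.

The lift $g$ fixes the apex $v$ near the initial point. So $g$ is loxodromic on $X$, the cone at $v$ has base $Y_g$, and $g$ fixes no other apex. Consequently the terminal point $z'$ lies within $3\sigma$ of some $x\in X$, and $\dot d(x,gx)\le9\sigma$. By (2) and (H3),
$$\dot d(v,z')\le\rho+3\sigma+\pi\sinh5\sigma+\lambda\sigma\log_2(2+1/\tau)<3\rho/2.$$
This is a contradiction.

*Step 4: (A2).* Let $d(\bar x,\bar y)\ge A$ and $\bar U=U(\bar x,\bar y;\sigma)\ne\{1\}$. By Step 3, no non-trivial element of $\bar U$ fixes an apex. So $[\bar x,\bar y]$ is thick. Lift it, together with $\bar U$.

The segment meets the image of $X$ within $3\rho$ of each end. This gives $x,y\in X$ on the lifted path with $\lambda d(x,y)\ge94\rho$. By (2), the lifts of the elements of $\bar U$ lie in $U(x,y;\pi\sinh(\sigma)/\lambda)$. Since
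$$94\rho\ge\lambda(2A+25\sigma)+25\pi\sinh\sigma,$$
Lemma 2.1 shows that they generate an infinite cyclic group. Thus $\langle\bar U\rangle$ is cyclic.

Suppose some non-trivial $\bar g\in\bar U$ has finite order. Extend the path from $\bar x$ by a segment to a point that $\langle\bar g\rangle$ moves by at most $\sigma$. The extension is again thick. By Step 2, the lift of $\bar g$ has finite order, a contradiction.

*Step 5: (A3).* Suppose $\bar g$ has infinite order and $\ell(\bar g)<\tau$. Put $m=\lfloor1/\tau\rfloor$. The cylinder of $\bar g$ is connected and unbounded, so it contains a point of the image of $X$. The elements $\bar g,\dots,\bar g^m$ move this point by at most $2\sigma$. Their lifts are $g,\dots,g^m$ for some $g$. By (2),
$$\ell(g)\le\pi\sinh(\sigma)/(\lambda m)\le1.$$
Hence $\bar g^N=1$, a contradiction. ∎

**Proposition 3.3.** *There is $\nu=\nu(\tau)$ with the following property. Let $(G,X,o)$ be admissible. Let $H\le G$ be infinite, non-abelian and generated by elements with $|h|\le1$. Suppose $H$ contains at least $\nu T$ such elements.*

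*Then there are a loxodromic $c\in H$ and $w_1,\dots,w_T\in H$ with $|w_i|\le\nu$ such that the following holds. For every $G^*$ as in Lemma 2.2, including $G^*=G$, and all $x_i\in G^*\setminus E(c)$ with $|x_i|\le40\sigma$, the family $x_1w_1,\dots,x_Tw_T$ is tight.*

*Proof.* **Choice of $c$.** Pick $h\in H$ with $10A\le|h|\le10A+1$. Suppose $\ell(h)\le1$ and $\ell(sh)\le1$ for every $s\in H$ with $|s|\le1$.

Apply (H4) to $h$ and $sh$, and note that $d(h^{-1}o,h^{-1}s^{-1}o)\le1$. This gives $(ho,sho)_o\ge5A-O(1)$. So every such $s$ moves by $O(1)$ both $o$ and a fixed point of $[o,ho]$ at distance $2A$ from $o$. By Lemma 2.1, $H$ is cyclic, a contradiction.

Thus some $c\in H$ has $\ell(c)>1$ and $|c|=O(A)$. Put $Y=Y_c$ and $E=E(c)$. The group $E$ is the same in $G$ and in $G^*$. By (H3), $d(o,Y)=O(A)$. Lemma 2.1, applied to $c$ and $gcg^{-1}$, gives
$$\operatorname{diam}(Y^{+e}\cap gY^{+e})=O(A+e)\qquad(g\in G^*\setminus E).\tag{3}$$

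**Choice of the words.** Suppose $t\notin E$ and $t'=e_1te_2$, with $e_1,e_2\in E$ and $|t|,|t'|\le1$. Both $o$ and $e_1o$ are $O(A)$-close to $Y$ and to $t'Y$. By (3), $|e_1|=O(A)$, and hence $|e_2|=O(A)$. Therefore each double coset of $E$ contains $O((A/\tau)^2)$ elements with $|t|\le1$.

Put $n=\lceil1/\tau\rceil$. For large $\nu$, we can choose $t_{ik}\in H\setminus E$ with $|t_{ik}|\le1$, for $i\le T$ and $k\le n$, such that the sets $Et_{ik}^{\pm1}E$ are pairwise disjoint. Let $b$ be a power of $c$ with $L\le|b|\le L+|c|$, and set
$$w_i=bt_{i1}bt_{i2}\cdots bt_{in}b,\qquad r_i=x_iw_i.$$
Enlarging $\nu$, we have $|w_i|\le\nu$.

**Tightness.** The periodic word $\cdots r_ir_i\cdots$ defines a broken line $P_i$. It consists of *long segments* $u[o,bo]$ separated by *joints* of length $O(1)$. Each long segment is $O(A)$-close to its *track* $uY$, and consecutive tracks are distinct.

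By (3), the Gromov products at the joints are $O(A)$. Since $L\gg A$, the local-to-global principle shows that $P_i$ runs along $Y_{r_i}$ within distance $O(A)$, advancing $L\pm O(A)$ with each long segment. In particular $\ell(r_i)\ge nL/2\ge1/\tau$.

Suppose $\operatorname{ov}(Y_{r_i},gY_{r_j})>100L$. Then $P_i$ and $gP_j$ fellow-travel within $O(A)$ along at least twenty long segments. By (3), long segments that fellow-travel for length $L/10$ have the same track. So no long segment does this with two consecutive long segments of the other line. Hence the joints of the two lines match within $L/5$, and corresponding long segments have equal tracks.

An ordered pair of tracks $(uY,u'Y)$ determines the double coset $Eu^{-1}u'E$. Among ten consecutive matched joints, two consecutive ones are labelled by $t$-letters in both lines. The choice of the $t_{ik}$ forces $i=j$, equal labels and equal orientations.

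Thus some element of $\langle r_i\rangle g\langle r_i\rangle$ stabilizes two distinct tracks. It is trivial by Lemma 2.1(a), so $g\in\langle r_i\rangle$. ∎

## 4. Proof of Theorem A

### 4.1. A space of periodic groups

For admissible $G$, iterate Proposition 3.2 with $T=0$. This gives a tower $G=G_0\to G_1\to\cdots$, with norms satisfying $|g|_j\le\lambda^j|g|$. Its direct limit is $G/G^N$. By Proposition 3.2(a), finite subgroups of $G$, and the sets $\{|g|_j\le1\}$, inject into the limit.

Fix a finite generating set $S$ of $\Gamma$. Call an admissible $G$ *good* if it is a non-abelian quotient of $\Gamma$, all its finite subgroups are cyclic, and $|s|\le1$ for $s\in S$. If $G$ is good, then so is every $G_j$.

The group $\Gamma$ itself is good for small $\tau$. To see this, scale its Cayley graph to be $\delta$-hyperbolic. Up to conjugacy there are finitely many sets $U(x,y;\sigma)$. A set that moves an unbounded set of points by at most $\sigma$ fixes a boundary point, and so generates a cyclic group. Hence $\mathrm{Ac}(D)$ holds for some $D$. By Lemma 2.1(b), shrinking the metric further gives $\mathrm{Ac}(A)$.

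We may also arrange that $|s|\le1$ for $s\in S$ and $|r_0|\le1$, where $r_0$ generates a fixed maximal cyclic subgroup. Finally, take $\tau$ below the positive infimum of $\ell$ on $\Gamma\setminus\{1\}$.

Let $\mathcal P$ be the set of $S$-marked groups $G/G^N$ with $G$ good. Let $\mathcal K$ be its closure in the compact space of marked groups.

**Lemma 4.1.** *Let $G$ be good and $P=G/G^N$.*

*(a) There is $C\ge2$ such that every $g\in G_j$ has word length at most $C^{j+1}(|g|_j+2)$.*

*(b) There is an integer $a$ such that $f_P(k,k^a,n)\le n$ for all $k\ge2$ and all $n$.*

*(c) Every group in $\mathcal K$ is an infinite quotient of $\Gamma/\Gamma^N$ with trivial centre, and its finite subgroups are cyclic.*

*Proof.* (a) Put $\Sigma_j=\{g\in G_j:|g|_j\le5\rho\}$. By (A1), each $g$ is a product of at most $|g|_j+2$ elements of $\Sigma_j$. By Proposition 3.2(c), each element of $\Sigma_{j+1}$ is the image of a product of boundedly many elements of $\Sigma_j$. Since $\Sigma_0$ is finite, elements of $\Sigma_j$ have word length at most $C^{j+1}$ for some $C$.

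(b) The graphs $\operatorname{Cay}(G_j,\Sigma_j)$ are uniformly quasi-isometric to $\delta$-hyperbolic spaces. By Dehn's algorithm, any relation of length $n$ over $\Sigma_j\supseteq S$ is a product of at most $n$ conjugates of relations of length at most $D$, with $D$ independent of $j$. Rewritten over $S$, those relations have length at most $DC^{j+1}$. For $j=\lceil\log_2k\rceil$, all relations of $P$ of length at most $k$ hold in $G_j$. This gives (b).

(c) A finite subgroup of $P$ lifts isomorphically to some $G_j$, so it is cyclic. Since $P$ is non-abelian, it is infinite. A central element of $P$ lifts to a central torsion element of some $G_j$. That lift lies in $E(g)\cong\mathbb Z$ for any loxodromic $g$, so it is trivial. All the listed properties are closed in the space of marked groups. ∎

We approximate $P$ by the following *modification at level $j$*. Form the free product of $G_j$ with finitely many cyclic groups of order $N$, possibly none. Apply Proposition 3.2 to a tight family for which the quotient $\bar G$ is generated by $S$. Then $\bar G$ is good, and $\bar G/\bar G^N\in\mathcal P$ has the same relations of length at most $\lambda^{-j}$ as $P$.

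**Lemma 4.2.** *For words $u,v$, let $\mathcal T_{u,v}\subseteq\mathcal K$ consist of the groups in which $u$ and $v$ commute or generate the whole group. This set is open and dense.*

*Proof.* Openness is clear. Suppose $[u,v]\ne1$ in $P\in\mathcal P$. Then $\langle u,v\rangle$ is infinite by Lemma 4.1(c). For large $j$, Proposition 3.3 therefore applies to $H=\langle u,v\rangle\le G_j$, with $T=|S|$.

Choose $t\in\{u,v\}\setminus E(c)$. For each $s\in S$, choose $x_s\in\{s,st\}\setminus E(c)$. The modification with relators $x_sw_s$ is generated by $u$ and $v$. ∎

### 4.2. Wide quadrilaterals

A *$(k,n,d)$-quadrilateral* is a loop $q_1q_2q_3q_4$ in a Cayley graph such that:

* its length is at most $n$;
* its label lies in $\langle\!\langle\mathcal S_k\rangle\!\rangle$;
* opposite sides are at distance at least $d>0$.

**Lemma 4.3.** *If $G$ has a $(k,n,d)$-quadrilateral, then $f_G(k,m,n)\ge d^2/m^2$ for all $m\ge k$.*

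*Proof.* This is the usual Besicovitch argument. Put $\alpha=\min\{d,\operatorname{dist}(\cdot,q_4)\}$ and $\beta=\min\{d,\operatorname{dist}(\cdot,q_1)\}$ on vertices, and extend linearly over edges. The integral of $\alpha\,\mathrm d\beta$ around the quadrilateral is $d^2$. Around a loop of length at most $m$, it has absolute value at most $m^2$. The integral is additive over a filling. ∎

**Lemma 4.4.** *For an integer $b\ge1$, let $\mathcal O_b\subseteq\mathcal K$ consist of the groups having a $(k,n,d)$-quadrilateral with $k\ge b$ and $d^2\ge k^bn$. This set is open and dense.*

*Proof.* Openness is clear. For density we insert a large grid, and certify its width in an auxiliary quotient containing a large finite abelian group.

Let $P=G/G^N\in\mathcal P$. With $C$ as in Lemma 4.1(a), put
$$k=\lceil4(\nu+2)C^{j+1}\rceil,\qquad D=k^{b+2},\qquad T=4D(D+1).$$
Then $T$ is bounded by a polynomial in $\lambda^{-j}$. The group $P$ is infinite and torsion, so by Gromov's theorem [7] its growth is not polynomially bounded. Hence, for infinitely many $j$, its ball of radius $\lambda^{-j}$ has at least $\nu T$ elements. Fix such a $j$, as large as we like.

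Consider the grid with vertices $\{0,\dots,D\}^2$ and edges directed right and up. It has $T/2$ edges. Proposition 3.3 with $H=G_j$ provides elements $w_{e,+}$ and $w_{e,-}$ for each edge $e$. Represent them by words of length at most $k/4$.

*The auxiliary group.* Let $F=(\mathbb Z/N)^{2D}$, written multiplicatively with basis $a_1,\dots,a_D,b_1,\dots,b_D$. Put $z_e=a_i$ if $e$ joins columns $i-1$ and $i$, and $z_e=b_i$ if $e$ joins rows $i-1$ and $i$.

The family $z_e^{\mp1}w_{e,\pm}$ is tight in $G_j*F$. Apply Proposition 3.2 and pass to the limit of the tower. We obtain a group $P'$ of exponent $N$, generated by $S$ and containing $F$, in which $w_{e,\pm}=z_e^{\pm1}$.

Choose independent uniform signs $\alpha_i,\beta_i$, and put
$$g_i=a_1^{\alpha_1}\cdots a_i^{\alpha_i},\qquad h_i=b_1^{\beta_1}\cdots b_i^{\beta_i}.$$
Send the grid vertex $(i,l)$ to $g_ih_l\in P'$. A bottom vertex and a top vertex differ by $g_i^{-1}g_{i'}h_D$. Given the $\alpha$'s, this element is uniformly distributed on $2^D$ values. The symmetric statement holds for the left and right sides.

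Choose $\eta>0$ with $(2|S|+1)^\eta\le\sqrt2$. The probability that some two vertices on opposite sides land within distance $\eta D$ is at most $2(D+1)^22^{-D/2}<1$. Fix signs for which this does not happen. Let $w_e$ be whichever of $w_{e,\pm}$ has the sign chosen for $z_e$.

*The modification.* Adjoin to $G_j$ a free factor $\langle y_v\rangle$ of order $N$ for each grid vertex $v\ne(0,0)$, and put $y_{(0,0)}=1$. For each edge $e$ from $v$ to $v'$, impose the relator $y_{v'}^{-1}y_vw_e$.

This family is tight by Proposition 3.3, and the quotient is generated by $S$. We obtain a modification $P''\in\mathcal P$. The assignment $y_{(i,l)}\mapsto g_ih_l$ defines a marked epimorphism $P''\to P'$.

Label the grid edges by the words $w_e$. Each square is a relation of $P''$ of length at most $k$, and the boundary has length at most $n=Dk$. Opposite sides are at distance at least $\eta D-k\ge\eta D/2=:d$ in $P'$, hence also in $P''$. Finally,
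$$d^2/n=\eta^2k^{b+1}/4\ge k^b$$
for large $j$. So $P''\in\mathcal O_b$. ∎

### 4.3. Conclusion

Let $\mathcal K_0\subseteq\mathcal K$ be the clopen set where $r_0$ has order $N$. It contains $\Gamma/\Gamma^N$, by Proposition 3.2.

Consider a group in the comeagre subset $\mathcal K_0\cap\bigcap\mathcal T_{u,v}$ of $\mathcal K_0$. Any two non-commuting elements generate it, so its proper subgroups are abelian. By Lemma 4.1(c), they are cyclic of order dividing $N$. A proper normal subgroup is therefore finite. Its centralizer has finite index, hence is the whole group. Since the centre is trivial, the group is simple. This proves part 1 for these groups.

For an integer $C\ge1$, let $\mathcal U_C$ be the set of pairs $(G,H)\in\mathcal K^2$ for which there are $k,m,n,d$ such that $G$ has a $(k,n,d)$-quadrilateral and
$$m\ge Ck,\qquad f_H(Ck,m,Cn)\le Cn,\qquad d^2>3C^4m^2n.$$
This set is open, because $f_H(Ck,m,Cn)$ depends only on the relations of $H$ of length at most $m$.

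It is also dense, because it contains $(\bigcap_b\mathcal O_b)\times\mathcal P$. Indeed, for $H\in\mathcal P$ take $a$ from Lemma 4.1(b), put $m=(Ck)^a$, and use a quadrilateral given by a sufficiently large $b$.

Let $(G,H)\in\bigcap_C\mathcal U_C$. For each $C$, Lemma 4.3 gives
$$f_G(k,Cm,n)>3C^2n\ge Cf_H(Ck,m,Cn)+Cn/m+C.$$
So (1) fails for every $C$, and $f_G\not\preccurlyeq f_H$.

Suppose there were a quasi-isometric embedding $G\to H$. For some $C$, it would send every $(k,n,d)$-quadrilateral with $d\ge C$ to a $(Ck,Cn,d/C)$-quadrilateral, after edges are replaced by geodesics. Lemma 4.3 would then give $f_H(Ck,m,Cn)>Cn$, a contradiction.

In particular $\mathcal K_0$ has no isolated point $G$, since $(G,G)$ would lie in every $\mathcal U_C$. Mycielski's theorem [8, Theorem 19.1] says that a comeagre relation on a non-empty perfect Polish space contains all ordered pairs of distinct points of some Cantor set. Apply it in $\mathcal K_0$ to the pairs in $\bigcap_C\mathcal U_C$ whose coordinates satisfy part 1. This proves Theorem A. ∎

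## 5. Proof of Theorem B

This section is independent of §§2–4, and notation is reset.

An edge path is a *$\Lambda$-path* if every subpath $q$ satisfies $|q|\le\Lambda\,d(q_-,q_+)$. Let $I_\Lambda(x,y)$ be the set of vertices lying on $\Lambda$-paths from $x$ to $y$. Say that a Cayley graph has *small $\Lambda$-intervals* if $\log|I_\Lambda(x,y)|=o(d(x,y))$.

Theorem B follows from Propositions 5.1 and 5.4.

### 5.1. Bounded exponent produces detours

**Proposition 5.1.** *Let $G$ have exponential growth and exponent at most $N$. Let $H$ have small $\Lambda$-intervals for $\Lambda=2N$. Then there is no quasi-isometric embedding $\phi:G\to H$.*

*Proof.* Suppose $\phi$ exists. The function
$$\omega(n)=\max\{d(\phi a,\phi b):d(a,b)\le n\}$$
is subadditive, so $\mu=\lim\omega(n)/n=\inf\omega(n)/n$ exists, and $\mu>0$. Fix $\eta>0$ and $n_0$ with $\omega(n_0)\le(\mu+\eta)n_0$.

Define the *image* of a path in $G$ by cutting it every $n_0$ edges and joining the $\phi$-images of the cut points and endpoints by geodesics. A path of length $l$ has image of length at most $(\mu+\eta)l+\omega(n_0)$.

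Take $n$ large. After precomposing $\phi$ with a translation, there is a word $u$ of length at most $n$ with $d(\phi(1),\phi(u))\ge\mu n$. Put $I=I_\Lambda(\phi(1),\phi(u))$.

Let $J$ consist of $1$ and all $g\in G$ such that the image of the path labelled $u$ starting at $g$ meets $I$. The fibres of $\phi$ have bounded size, so $|J|=O(n|I|)=e^{o(n)}$.

For each $v$ in the ball of radius $\eta n$, let $i(v)\le N$ be the least positive integer with $(uv)^{i(v)}\in J$. The ball has more than $N^2|J|^2$ elements. So it contains a set $V$ with $|V|>N|J|$ on which $i=i(v)$ and $h=(uv)^i$ are constant.

Fix $v\in V$. For $v'\in V$, the element $w=v^{-1}v'=(uv)^{-1}(uv')$ commutes with $h$. Since $|V|>N|J|$, we can choose $v'$ so that $w(uv)^l\notin J$ for $0\le l<i$.

The path from $1$ labelled $w(uv)^iw^{-1}$ ends at $h$. So does the path from $u$ labelled $v(uv)^{i-1}$. Together they join $1$ to $u$. They contain at most $2N-1$ copies of $u$, all starting outside $J$. The remaining pieces have total length at most $(2N+4)\eta n$.

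Give weight $\Lambda$ to the edges of $H$ with both ends in $I$, and weight $1$ to all other edges. A path of least weight is a $\Lambda$-path. If it joins $\phi(1)$ to $\phi(u)$, it therefore lies in $I$ and has weight at least $\Lambda\mu n$.

Compare this with the piece-by-piece image of our path:
$$2N\mu n\le(\mu+\eta)\big(2N-1+\Lambda(2N+4)\eta\big)n+O(1).$$
Letting $n\to\infty$ and then $\eta\to0$ gives $2N\le2N-1$, a contradiction. ∎

### 5.2. Diagrams over free Burnside groups

Fix an integer $\Lambda\ge3$, and $\xi>0$ sufficiently small in terms of $\Lambda$. We use reduced disc diagrams over Olshanskii's presentation of $B(s,M)$, whose relators are $M$-th powers. As usual, "cell" means a relator cell, and $0$-refinements are made when cutting.

A contiguity subdiagram of a cell $\Pi$ to a boundary section $q$ is bounded by an *inner arc* on $\partial\Pi$, an *outer arc* on $q$, and two *side arcs*. Its *degree* is the length of the inner arc divided by $|\partial\Pi|$.

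By the lowest parameter principle and Lemma 19.4 of [10], the following hold for all sufficiently large odd $M\ge1/\xi$, independently of $s$. All numbers refer to [10].

* **(D1)** The perimeter of a cell is at most twice that of the diagram (Corollary 17.1).
* **(D2)** Suppose a diagram has a cell and its boundary is divided into four sections. Then some cell has disjoint contiguity subdiagrams to these sections, at most one to each, of total degree greater than $1-\xi$ (Corollary 16.1).
* **(D3)** Side arcs are shorter than $\xi|\partial\Pi|$. If the degree is at least $\xi$, the inner arc is at most twice as long as the outer arc (Lemmas 15.3 and 15.4).
* **(D4)** The inner arc is a $2$-path in its contiguity subdiagram. Any cell $\pi$ of that subdiagram with contiguity degree at least $\xi$ to the inner arc satisfies $|\partial\pi|<\xi|\partial\Pi|$ (Lemmas 15.1 and 15.5, Theorem 17.1).
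* **(D5)** An arc comprising at most a quarter of a relator loop is a $2$-path in the Cayley graph (Corollary 17.1, Lemma 19.5, Theorem 17.1).

**Lemma 5.2.** *Consider a reduced diagram with boundary $pt_1qt_2$, where $p$ and $q$ are $\Lambda$-paths in the diagram. Let $\theta$ be a positive integer with $\theta\ge|t_1|,|t_2|$ and $\theta\ge3\xi|\partial\Pi|$ for every cell $\Pi$. Suppose a vertex $z\in q$ is at distance more than $3\Lambda\theta$ from $p$ in the diagram.*

*Then some cell has contiguity subdiagrams to both $p$ and $q$ such that:*

* *$z$ lies on the outer arc on $q$;*
* *both inner arcs have length at least $\theta$;*
* *corresponding ends of the two outer arcs are at distance at most $3\theta$.*

*Proof.* Let $q'$ be the shortest subpath of $q$ containing $z$ whose ends are at distance $\theta$ from $p$. Then $d(q',p)=\theta$. Join its ends to nearest points of $p$ by geodesics $s_1,s_2$.

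The two parts of $q'$ on either side of $z$ are each longer than $2\Lambda\theta$. Hence $d(s_1,s_2)>2\theta$. The paths $s_1,q',s_2$ and a subpath $p'$ of $p$ bound a subdiagram. It has a cell, since otherwise $z$ would lie on one of the other three sides.

Take $\Pi$ from (D2), and put $P=|\partial\Pi|$. Call a side *present* if it has a contiguity subdiagram. Cyclically consecutive outer arcs are joined by *links*, each made of two side arcs and an uncovered arc of $\partial\Pi$. A link has length less than $3\xi P\le\theta$, so it cannot join opposite sides. Thus either all four sides are present, or the present sides are among two adjacent ones.

In the latter case, (D3) shows that the outer arcs have total length at least $P/3$. If only one side is present, its outer arc has length at most $3\Lambda\xi P$, a contradiction.

Otherwise the present sides are some $s_i$ and one of $p',q'$. Let $c$ be their common corner. Let $l$ be the link joining the ends $x\in s_i$ and $y$ of the outer arcs that are farther from $c$. We claim $d(x,c)\le|l|$.

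* If $y\in p'$, this holds because $d(x,c)=d(x,p)$.
* If $y\in q'$, it follows from $\theta\le d(y,p)\le|l|+\theta-d(x,c)$.

So the outer arcs have total length at most $(1+2\Lambda)|l|<P/3$, again a contradiction.

Therefore all four sides are present. The links show that the outer arc on $q'$ omits at most $2\Lambda\theta$ at each end, so it contains $z$. The links and the $s_i$ give the bound $3\theta$.

Finally, each of the two inner arcs extends to a path from $s_1$ to $s_2$ by adding side arcs and uncovered arcs of total length less than $\theta$. So each is longer than $\theta$. ∎

**Corollary 5.3.** *Let $\theta$ be a positive integer with $\theta\ge3\xi|\partial\Pi|$ for all cells of a reduced diagram. In any contiguity subdiagram of a cell $\Pi$ to a $\Lambda$-path, the inner and outer arcs are at Hausdorff distance at most $3\Lambda\theta$.*

*Proof.* Otherwise, apply Lemma 5.2 inside that subdiagram. It gives a cell $\pi$ with an arc of length at least $\theta$ contiguous to the inner arc. The degree of this contiguity is at least $\xi$, and $|\partial\pi|\ge\theta\ge\xi|\partial\Pi|$. This contradicts (D4). ∎

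### 5.3. Counting intervals

**Proposition 5.4.** *For every integer $\Lambda\ge3$, all sufficiently large odd $M$ and all $s\ge2$, the group $B(s,M)$ has small $\Lambda$-intervals.*

*Proof.* Put $T=10\Lambda$. For an integer $t\ge1$, let $Z_t(a,b)$ be the set of midpoints of $\Lambda$-paths of length $2Tt$ whose ends are within $t$ of $a$ and $b$ respectively. Let $F(t)$ be the maximum of $|Z_{t'}(a,b)|$ over $t'\le t$ and all $a,b$. We claim that, for large $t$,
$$F(t)\le Ct^8F(\lfloor t/100\rfloor)^5,\tag{4}$$
where $C$ may depend on $s$, $M$ and $\Lambda$.

Put
$$t'=\lfloor t/100\rfloor,\qquad\theta=\lceil48\xi Tt\rceil,\qquad e=3\Lambda\theta.$$
Since $\xi$ is small and $t$ is large, $100Te\le t'/\Lambda$.

Fix $a,b$ with $Z_t(a,b)\ne\emptyset$, and a geodesic $p_0$ between them. Then $|p_0|\le(2T+2)t$. Define
$$Z=\bigcup_{a',b'\in p_0}Z_e(a',b'),\qquad W=p_0\cup\{x(x^{-1}x')^i:x,x'\in Z,\ 0\le i<M\}.$$
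The set $W$ has $O(t^4F(t')^2)$ vertices.

Let $q$ be a path as in the definition of $Z_t(a,b)$, with midpoint $z$. Let $y$ be either vertex at distance $Tt'$ from $z$ along $q$. We show that
$$d(y,W)\le t'.\tag{5}$$
It follows that $z\in Z_{t'}(w,w')$ for some $w,w'\in W$, which gives (4).

Join the ends of $q$ to nearest points of $p_0$ by geodesic *legs*, of length at most $t$. The legs and the subpath of $p_0$ between them form a path $p$. Its middle part has length at least $4t$, and the nearest-point choice then makes $p$ a $3$-path.

Since $q$ is a $\Lambda$-path, its points from $y$ onwards are at distance at least $8t$ from the first leg. Likewise, its points up to $y$ are at distance at least $8t$ from the second leg. So (5) holds if $d(y,p)\le t'$. Assume that $d(y,p)>t'$.

A reduced diagram for $pq^{-1}$ has perimeter at most $8Tt$. By (D1), its cells have perimeter at most $16Tt$. Lemma 5.2 and Corollary 5.3 therefore give a relator loop $R$ in the Cayley graph, and subpaths $p_1\subseteq p$ and $q_1\subseteq q$, such that:

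* $y\in q_1$ and $d(y,R)\le e$;
* the ends of $p_1$ are within $e$ of the ends of $q_1$;
* an arc $\alpha$ of $R$ is at Hausdorff distance at most $e$ from $p_1$, with corresponding ends within $e$.

We have $|q_1|\ge2(t'-e)$, and hence $|p_1|\ge t'/\Lambda$. If $p_1$ meets a leg, one of its ends is at distance at least $7t$ from that leg. So in every case $p_1$ contains a subpath of $p_0$ of length at least $t'/\Lambda$.

A middle vertex of that subpath is at distance at least $t'/(7\Lambda)\ge14Te$ from the legs and from the ends of $p_1$. Choose $x\in\alpha$ within $e$ of it. The arc $\alpha$ extends at least $10Te$ on each side of $x$. This portion of $\alpha$ is more than $e$ from the legs, so it lies within $e$ of $p_0$.

The period of $R$ has length $|R|/M\le16Tt/M\le e$. Let $x'$ be the vertex one period after $x$. By (D5), the arcs of length $2Te$ centred at $x$ and $x'$ are $\Lambda$-paths. Hence $x,x'\in Z$.

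The points $x(x^{-1}x')^i$ lie in $W$ and are $e$-dense in $R$. Thus $d(y,W)\le2e\le t'$. This proves (5), and so (4).

Since $5<\sqrt{100}$, iterating (4) gives $\log F(t)=O(\sqrt t)$.

Now consider $\Lambda$-paths with given ends and given length $l\ge2T^2$. The vertex in position $\lfloor l/2\rfloor$ lies in the set $Z_{\lfloor l/2T\rfloor}$ of those ends, so it has at most $F(l)$ possible values. For $l<2T^2$ it has boundedly many.

Any prescribed position on the path is reached by at most $\log_2l+1$ bisections. Sum over all positions and all lengths $l\le\Lambda n$, where $n=d(x,y)$. We obtain
$$\log|I_\Lambda(x,y)|=O(\sqrt n\log n)=o(n).\qquad∎$$
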